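\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,hyperref}
\numberwithin{equation}{section}

\newcommand{\bS}{\mathbb S}
\newcommand{\hS}{\widehat{\mathbb S}}
\newcommand{\Zp}{\mathbb Z_{(p)}}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\E}{\mathbb E}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Alg}{\mathsf{Alg}}
\newcommand{\hco}{\mathrm{hco}\,}
\newcommand{\Tot}{\operatorname{Tot}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\map}{\operatorname{map}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\colim}{\operatorname*{colim}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\SP}{\mathrm{SP}}
\newcommand{\oSP}{\overline{\mathrm{SP}}{}}
\newcommand{\DD}{\mathscr D}
\newcommand{\cA}{\mathscr A}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
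\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}

\title[$BP$ is a Hopf-Galois extension of the sphere]{The Brown-Peterson spectrum is a Hopf-Galois extension of the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Hopf-Galois extension, Brown-Peterson spectrum, Ravenel spectra, Koszul duality.}
\subjclass[2020]{Primary: 55P43; Secondary: 16T05, 55N22, 55P42}

\begin{document}

\begin{abstract}
In this article we prove that, for every prime $p$, the unit map from the $p$-local sphere to the Brown-Peterson spectrum $BP$ is a homotopic Hopf-Galois extension of associative ring spectra. More generally, we realize Ravenel's spectra $T(n)$ as a tower from the sphere to $BP$ in which each term is a Hopf-Galois extension of every earlier term. The Hopf algebras are constructed by Koszul duality from graded commutative ring spectra whose cells all have dimension zero. The construction also shows that $T(n)$ admits the structure of an $\E_2$-ring, for all $n$ and $p$.
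\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Rognes brought Hopf-Galois theory into stable homotopy theory in order to accommodate the unit map of the complex cobordism spectrum $MU$ \cite{rognes}. Hess \cite{hess}, and then Berglund and Hess \cite{berglund-hess}, developed the theory for associative algebras in a general homotopical setting and brought out its connection with Koszul duality. Over the sphere, the examples of interest have been Thom spectra. At a prime $p$, however, one usually replaces $MU$ by its summand $BP$, and approaches $BP$ through Ravenel's spectra $T(n)$. These are defined by idempotents, and their definition supplies no Hopf algebra.

In this article we show that Hopf-Galois theory nevertheless applies to all of them. Koszul duality takes over the role that loop spaces play for Thom spectra.

\subsection{The classical framework}

For commutative rings, a faithfully flat Hopf-Galois extension is the coordinate ring of a torsor under an affine group scheme. Formal groups provide two torsors that are relevant here.

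Let $F$ be a one-dimensional formal group. The coordinates on $F$ with a prescribed derivative form a torsor under the multiplicative group of functions on $F$ with value $1$ at the origin. This is the algebra behind Rognes's example. The action does not preserve $p$-typical coordinates.

One may instead invert a coordinate and regard it as a curve in $F$. Curves can be added using the group law of $F$, and over a $\Zp$-algebra the $p$-typical curves with a prescribed derivative form a torsor under the $p$-typical curves with derivative zero. This suggests that $BP$ could be Hopf-Galois, for a Hopf algebra quite different from the one that coacts on $MU$. We use this picture only as a guide.

\subsection{The homotopic framework}

We use the two conditions of Rognes, formulated for associative algebras in the $\infty$-category of spectra; see \cite{beardsley-bialg,ergus} for foundations. A \emph{bialgebra} $K$ is a coalgebra in algebras. A \emph{$K$-comodule algebra} is a right $K$-comodule in algebras or, equivalently, an algebra in $K$-comodules. The \emph{homotopy coinvariants} $N^{\hco K}$ of a comodule $N$ are the totalization of its cobar complex $N\otimes K^{\otimes\bullet}$.

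\begin{definition}
A morphism $A\to B$ of $K$-comodule algebras, with trivial coaction on $A$, is a \emph{homotopic $K$-Hopf-Galois extension} if the induced map $A\to B^{\hco K}$ and the Galois map
$$\beta\colon B\otimes_A B\longrightarrow B\otimes_A B\otimes K\longrightarrow B\otimes K$$
are equivalences. We call $K$ a \emph{Hopf algebra} if its unit map is such an extension.
\end{definition}

Rognes showed that $MU$ is a Hopf-Galois extension of the sphere with respect to $\Sigma^\infty_+BU$ \cite[\S 12.2]{rognes}. The argument extends to Thom spectra of loop maps \cite{roth}. Beardsley obtained intermediate extensions, among them $X(k)\to X(k+1)$, where $X(k)$ is the Thom spectrum over $\Omega SU(k)$ \cite{beardsley-thom}. Mahowald's description of Eilenberg-Mac\,Lane spectra as Thom spectra \cite{mahowald} gives further examples \cite{beardsley-morava}.

Now localize at $p$, and write $\bS$ for the $p$-local sphere. The spectrum $T(n)$ is the summand of $X(p^n)$ containing the unit. It is a homotopy ring spectrum with $BP_*T(n)=BP_*[t_1,\dots,t_n]$ \cite[\S 6.5]{ravenel}. The main result of this article is the following.

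\begin{theorem}\label{thm:main}
For every prime $p$ there is a tower of $\E_2$-algebras
$$\bS=B_0\longrightarrow B_1\longrightarrow B_2\longrightarrow\cdots\longrightarrow B_\infty$$
with the following properties.
\begin{enumerate}
\item For $n<\infty$, $B_n\simeq T(n)$ as homotopy ring spectra. Moreover $B_\infty\simeq BP$ as $\E_2$-algebras, where $BP$ has the structure obtained from Quillen's idempotent in \cite{chadwick-mandell}.
\item For all $0\le m<n\le\infty$, the map $B_m\to B_n$ is a homotopic Hopf-Galois extension with respect to a connective Hopf algebra $K_{m,n}$ such that
$$H_*(K_{m,n};\Zp)\cong\Zp[y_{m+1},\dots,y_n],\qquad |y_i|=2p^i-2.$$
\end{enumerate}
In particular there is a Hopf algebra $K=K_{0,\infty}$ coacting on $BP$ for which
$$\bS\xrightarrow{\ \sim\ }BP^{\hco K}\qquad\text{and}\qquad \beta\colon BP\otimes BP\xrightarrow{\ \sim\ }BP\otimes K.$$
\end{theorem}

The extensions in (2) are extensions of associative algebras. There can be no commutative version, since $BP$ is not an $\E_\infty$-ring \cite{lawson,senger}.

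Part (1) is of independent interest. Basterra and Mandell proved that $BP$ is an $\E_4$-ring \cite{basterra-mandell-bp}. For $T(n)$, the best general result known to us is the $\E_1$-structure of Beardsley and Lawson \cite{beardsley-lawson}. The question of an $\E_2$-structure arises in \cite{akq,devalapurkar}, and Theorem \ref{thm:main} answers it affirmatively.

\subsection{Structure of this paper}

Section \ref{sec:koszul} collects the Koszul duality that we need. Proposition \ref{prop:galois} produces Hopf-Galois extensions from bar constructions; it is a spectral form of the cobar examples in \cite[\S 4]{berglund-hess}. We then attach a graded $\E_2$-algebra $A^!$ to a graded commutative algebra $A$. The case of one polynomial generator, and the associated shearing functor, are due to Lurie \cite{lurie-rotation}.

In Section \ref{sec:tower} we construct graded commutative algebras $D_n$ that lift the polynomial rings $\Zp[u_0,\dots,u_n]$ to the sphere, in such a way that a power operation connects $u_{i-1}$ to $u_i$ (Theorem \ref{thm:tower}). This step is related to the question of lifting free $\delta$-rings raised by Carmeli, Nikolaus and Yuan \cite{cny}. For us it is only a tool, and we prove just the statement we need. The obstructions vanish by a consequence of the Segal conjecture, proved in Appendix \ref{app}.

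Section \ref{sec:main} contains the proof of Theorem \ref{thm:main}. The homology of $D_n^!$ is polynomial on classes $y_0,\dots,y_n$, and $B_n$ is obtained by shearing and setting $y_0=1$. The power operation in $D_n$ becomes a Steenrod operation in $D_n^!$, and this determines the whole coaction of the dual Steenrod algebra (Proposition \ref{prop:coaction}).

\subsection{Conventions}
\begin{itemize}
\item We work with $\infty$-categories, and spectra are $p$-local. A spectrum is $j$-connective if its homotopy vanishes below degree $j$. Mapping spectra are denoted $\map$.
\item An algebra is an $\E_1$-algebra, and a commutative algebra is an $\E_\infty$-algebra. We regard $\E_2$-algebras as algebras in the symmetric monoidal $\infty$-category $\Alg$ of algebras \cite[\S 5.1.2]{lurie-ha}. Relative tensor products in $\Alg$ are computed on underlying spectra.
\item Homology has coefficients in $\Fp$ unless otherwise stated. We write $\zeta_i$ for the conjugate Milnor generator of degree $2p^i-2$ in the dual Steenrod algebra $\mathcal A_*$. For $p=2$ this means the square of the usual generator, and $P^1$ means $Sq^2$. Thus $\Delta\zeta_j=\sum_i\zeta_i\otimes\zeta_{j-i}^{p^i}$.
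\item When $n=\infty$, a list of generators ending at the index $n$ is understood to be infinite.
\end{itemize}

\section{Elements of Koszul duality}\label{sec:koszul}

\subsection{Hopf-Galois extensions from bar constructions}

Let $\Lambda$ be an $\E_2$-algebra with an augmentation $\varepsilon\colon\Lambda\to\bS$. We call $\Lambda$ \emph{connected} if the fiber of $\varepsilon$ is $1$-connective. A \emph{$\Lambda$-algebra} is a right $\Lambda$-module in $\Alg$.

The bar construction $K=\bS\otimes_\Lambda\bS$ is a coalgebra in $\Alg$, hence a bialgebra. The functor $-\otimes_\Lambda\bS$ takes $\Lambda$-algebras to $K$-comodule algebras, and right $\Lambda$-modules to $K$-comodules; see \cite[\S 5.2.2]{lurie-ha} and \cite[\S 3]{bcn}. The cobar complex of $M\otimes_\Lambda\bS$ is the resolution of $M$ by the monad $\varepsilon^*(-\otimes_\Lambda\bS)$. In particular it is coaugmented by $M$.

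\begin{proposition}\label{prop:galois}
If $\Lambda$ is connected and $A$ is a connective $\Lambda$-algebra, then $K$ is a Hopf algebra, and $A\to B=A\otimes_\Lambda\bS$ is a homotopic $K$-Hopf-Galois extension.
\end{proposition}

\begin{proof}
The skeletal filtration of the bar construction shows that $K\simeq\bS\oplus\overline K$ with $\overline K$ $2$-connective. If $N$ is a $j$-connective comodule, the $s$th layer $\Sigma^{-s}N\otimes\overline K{}^{\otimes s}$ of the totalization tower of its cobar complex is therefore $(j+s)$-connective. This has two consequences.
\begin{enumerate}
\item[(a)] The spectrum $N^{\hco K}$ is $j$-connective, and $\pi_jN^{\hco K}\cong\pi_jN$. Hence coinvariants reflect equivalences between bounded below comodules.
\item[(b)] For a connective right $A$-module $X$, the map $X\otimes_AB^{\hco K}\to(X\otimes_AB)^{\hco K}$ is an equivalence.
\end{enumerate}

Let $M$ be a connective right $\Lambda$-module, and consider the map $M\to(M\otimes_\Lambda\bS)^{\hco K}$. It is an equivalence if $M$ is restricted along $\varepsilon$, since the resolution then splits. As $\pi_0\Lambda=\Zp$, this covers modules with a single nonzero homotopy group. By exactness it covers $\tau_{<j}M$. For $\tau_{\ge j}M$, both sides are $j$-connective by (a). Since $j$ is arbitrary, the map is an equivalence for $M$. In particular $A\simeq B^{\hco K}$.

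Let $K$ coact on $B\otimes_AB$ through the right-hand factor. Then $\beta$ is the map to the cofree comodule $B\otimes K$ that is adjoint to the multiplication $B\otimes_AB\to B$. By (b) it induces the equivalence $B\otimes_AA\to B$ on coinvariants, so it is an equivalence by (a). The case $A=\bS$, with the action given by $\varepsilon$, shows that $K$ is a Hopf algebra.
\end{proof}

\subsection{Graded commutative algebras}

A graded spectrum is a family $X=(X_w)_{w\in\mathbb Z}$, and we call $w$ the \emph{weight}. Graded spectra are symmetric monoidal under Day convolution. A graded commutative algebra $A$ is \emph{connected} if $A_0=\bS$ and $A_w=0$ for $w<0$. It has \emph{finite type} if each $A_w$ is a finite spectrum.

Connected graded commutative algebras form a pointed $\infty$-category, with zero object $\bS$ and coproduct $\otimes$. We write $X\odot A$ for the tensor of $A$ with a pointed space $X$, so that $S^1\odot A=\bS\otimes_A\bS$. Relative tensor products preserve finite type, since in each weight the bar construction has only finitely many nontrivial skeletal layers.

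The derived indecomposables of $A$ are given by
\begin{equation}\label{eq:Q}
Q(A)\simeq\colim_m\Sigma^{-m}\,\overline{S^m\odot A},
\end{equation}
where the overline denotes the augmentation ideal \cite{basterra-mandell-taq}. The functor $Q$ preserves colimits and sends the free commutative algebra $\Sym(X)$ to $X$.

\begin{lemma}\label{lem:first-weight}
Let $A\to A'$ be a map of connected graded commutative algebras that is an equivalence in weights less than $w$. Then the cofiber of $A_w\to A'_w$ maps by an equivalence to the cofiber of $Q(A)_w\to Q(A')_w$.
\end{lemma}

\begin{proof}
The filtration by powers of the augmentation ideal has layers $\Sym^r(Q(A))$ and is finite in each weight; see \cite{harper-hess}. For $r\ge2$, the weight $w$ part of the $r$th layer depends only on the part of $A$ in weights less than $w$.
\end{proof}

\begin{example}\label{ex:sp}
Let $\SP^\ell$ be the $\ell$th symmetric power of the sphere spectrum, and put $\oSP^\ell=\SP^\ell/\SP^{\ell-1}$. Let $\bS[u]$ be the monoid algebra of $\mathbb N$, with $u$ in weight $1$. Computing the tensor levelwise on a simplicial sphere gives, for $\ell\geq 1$,
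$$(S^m\odot\bS[u])_\ell\simeq\Sigma^\infty\big((S^m)^{\wedge\ell}/\Sigma_\ell\big).$$
Hence $Q(\bS[u])_\ell\simeq\oSP^\ell$. For $m=2$ we get $\CP^\ell/\CP^{\ell-1}=S^{2\ell}$. The map $\Sigma^{-2}S^{2\ell}\to\oSP^\ell$ in \eqref{eq:Q} is induced by the standard map $\Sigma^{-2}\CP^\ell\to\SP^\ell$.

We recall that $\oSP^\ell$ is $p$-locally trivial unless $\ell$ is a power of $p$ \cite{nakaoka,mitchell-priddy}. In particular there is a cofiber sequence
\begin{equation}\label{eq:boundary}
\Sigma^{-1}\oSP^p\xrightarrow{\ \partial\ }\bS\longrightarrow\SP^p.
\end{equation}
\end{example}

\subsection{The Koszul dual and shearing}

\begin{definition}
Let $A$ be a connected graded commutative algebra of finite type. Its \emph{Koszul dual} is the graded spectrum $A^!$ with
$$A^!_w=\map\big((S^2\odot A)_w,\bS\big).$$
\end{definition}

The sphere $S^2$ is an $\E_2$-cogroup, and $-\odot A$ takes wedges to tensor products. Hence $A^!$ is an augmented graded $\E_2$-algebra, contravariantly functorial in $A$. The multiplication of $S^2\odot A$ dualizes to a compatible comultiplication on $A^!$. The construction preserves tensor products and commutes with base change to $\Zp$ and to $\Fp$.

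\begin{lemma}\label{lem:polynomial}
We have $\bS[u]^!_\ell\simeq S^{-2\ell}$ for $\ell\ge0$, and the multiplication maps $\bS[u]^!_a\otimes\bS[u]^!_b\to\bS[u]^!_{a+b}$ are equivalences for $a,b\geq0$.

If $A\otimes\Zp$ is a discrete polynomial algebra on generators $u_i$, then $H_*(A^!;\Zp)$ is a polynomial algebra on primitive classes $y_i$, where $y_i$ has degree $-2$ and the same weight as $u_i$. A map that kills some of the $u_i$ induces the inclusion of the subalgebra on the remaining $y_i$.
\end{lemma}

\begin{proof}
By Example \ref{ex:sp}, $(S^2\odot\bS[u])_\ell$ is the one-point compactification of $\mathbb C^\ell/\Sigma_\ell$. The comultiplication induced by the pinch map is the collapse onto the configurations with $a$ points in the left half-plane and $b$ points in the right half-plane. It has degree one, which proves the first assertion. The generator of $H_*(\bS[u]^!;\Zp)$ is primitive because it has the lowest positive weight.

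A discrete graded commutative algebra is determined, functorially, by its graded ring $\pi_0$. So $A\otimes\Zp$ is the tensor product of the algebras $\bS[u_i]\otimes\Zp$, and the remaining assertions follow.
\end{proof}

\begin{lemma}\label{lem:em}
Let $A\to A'$ be a map of connected graded commutative algebras of finite type, and put $C=A'\otimes_A\bS$. The natural map
$$(A')^!\otimes_{C^!}\bS\longrightarrow A^!$$
is an equivalence of left $(A')^!$-modules in graded algebras.
\end{lemma}

\begin{proof}
The map comes from the commuting square of $\E_2$-algebras obtained by dualizing the pushout that defines $C$. We check that it is an equivalence of graded spectra.

Put $G=S^2\odot A$, $G'=S^2\odot A'$ and $G''=S^2\odot C$. Then $G\to G'\to G''$ is a cofiber sequence of cogroups in commutative algebras. In any $\infty$-category with finite limits, the bar construction for the kernel of a homomorphism acting on its source is the \v Cech nerve of that homomorphism. The cobar complex $G'\otimes(G'')^{\otimes\bullet}$ is therefore the Amitsur complex of $G\to G'$.

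The fiber of the map from $G$ to $\Tot_s$ of this complex is the $(s+1)$st tensor power, over $G$, of the fiber of $G\to G'$. It vanishes in weights at most $s$. Dualizing in each weight gives the result.
\end{proof}

\begin{lemma}[Shearing, cf.~\cite{lurie-rotation}]\label{lem:shear}
There is a colimit-preserving $\E_2$-monoidal functor $\Phi$ from graded spectra to spectra, with
$$\Phi X\simeq\bigoplus_w\Sigma^{2w}X_w,$$
and a map of $\E_2$-algebras $e\colon\Phi(\bS[u]^!)\to\bS$ that is an equivalence on the summand of each weight $w\geq0$.
\end{lemma}

\begin{proof}
Graded $\E_2$-algebras are lax $\E_2$-monoidal functors. By Lemma \ref{lem:polynomial}, $\bS[u]^!$ thus defines an $\E_2$-map from $\mathbb N$ to the Picard space of $\bS$. It extends over the group completion to an $\E_2$-map $\sigma$ on $\mathbb Z$, with $\sigma(w)\simeq S^{-2w}$. Let $Y$ be the graded $\E_2$-algebra corresponding to $\sigma$. It receives a map from $\bS[u]^!$ that is an equivalence in nonnegative weights.

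By the universal property of Day convolution, $w\mapsto\sigma(w)^\vee$ extends to a colimit-preserving $\E_2$-monoidal functor $\Phi$. Its right adjoint sends $\bS$ to the graded $\E_2$-algebra $w\mapsto\map(\sigma(w)^\vee,\bS)$, which is $Y$. The counit gives $\Phi(\bS[u]^!)\to\Phi Y\to\bS$, and on each summand this is the evaluation $\sigma(w)\otimes\sigma(w)^\vee\to\bS$.
\end{proof}

\section{A tower of graded commutative algebras}\label{sec:tower}

The goal of this section is the following theorem.

\begin{theorem}\label{thm:tower}
There is a tower $D_\infty\to\cdots\to D_1\to D_0=\bS[u_0]$ of connected graded commutative algebras with the following properties.
\begin{enumerate}
\item Each $(D_n)_w$ is a finite sum of copies of $\bS$, and $\pi_0D_n=\Zp[u_0,\dots,u_n]$ with $u_i$ in weight $p^i$. The map $D_n\to D_m$ fixes $u_i$ for $i\le m$ and kills $u_i$ for $i>m$.
\item For $1\le n<\infty$, the operation $P^1$ is nonzero on $H^2\big((S^2\odot D_n)_{p^n}\big)$.
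\end{enumerate}
\end{theorem}

The monoid algebras $\bS[u_0,\dots,u_n]$ satisfy (1) but not (2). We deform them, one weight at a time, along the filtration by the length of monomials.

\subsection{Filtered algebras}

Until the last step of the proof we work with $p$-complete spectra and completed tensor products, and we write $\hS$ for the unit. Filtrations $F_\ell Z$ are increasing and vanish for $\ell<0$. We write $|Z|$ for the colimit. The functors $|-|$ and $\gr$ are symmetric monoidal and preserve colimits, so they commute with $\Sym$, $\odot$ and $Q$. All the filtered graded spectra below have $\gr_\ell=0$ in weight $w$ when $\ell>w$.

Let $\hS\langle\ell\rangle$ denote the filtered spectrum that is $0$ below filtration $\ell$ and $\hS$ from filtration $\ell$ on. A filtered map $Z\to\hS\langle\ell\rangle$ is the same as a map $|Z|/F_{\ell-1}Z\to\hS$.

\begin{lemma}\label{lem:extend}
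Let $Z$ have a finite filtration such that $\map(\gr_\ell Z,\hS)$ is connective for all $\ell$. For $j<\ell$, every map $F_\ell Z/F_jZ\to\hS$ extends over $|Z|/F_jZ$. In particular, every map $\gr_\ell Z\to\hS$ is induced by a filtered map $Z\to\hS\langle\ell\rangle$.
\end{lemma}

\begin{proof}
The obstruction lies in $\pi_{-1}\map(|Z|/F_\ell Z,\hS)$, which is zero.
\end{proof}

Let $P_n$ be the monoid algebra $\hS[u_0,\dots,u_n]$. We give it two gradings, in which $u_i$ has weight $p^i$ and \emph{length} $1$. There is a projection $P_n\to P_{n-1}$ killing $u_n$. Since $Q$ takes tensor products to sums, Example \ref{ex:sp} gives
\begin{equation}\label{eq:QP}
Q(P_n)_{w,\ell}\simeq
\begin{cases}
\oSP^\ell&\text{if $w=\ell p^i$ for some $0\le i\le n$, and $\ell\geq 1$},\\
0&\text{otherwise.}
\end{cases}
\end{equation}

\begin{proposition}\label{prop:filtered}
There is a tower of connected graded filtered commutative algebras $\DD_n$, for $0\le n<\infty$, whose associated graded is the tower of the $P_n$, and such that $\DD_0$ is $P_0$ with the split filtration. For $n\ge1$ there is an equivalence
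$$F_pQ(\DD_n)_{p^n}\simeq\SP^p$$
under which the projection to $\gr_p$ is the collapse map $\SP^p\to\oSP^p$.
\end{proposition}

\begin{proof}
Suppose that $\DD_{n-1}$ has been constructed. We build a sequence of filtered commutative algebras $\cA^0\to\cA^1\to\cdots$ over $\DD_{n-1}$, starting with the unit, together with compatible maps $\gr\cA^w\to P_n$ over $P_{n-1}$. We require that $\gr\cA^w\to P_n$ be an equivalence in weights at most $w$, and that $Q(\cA^w)$ be concentrated in weights at most $w$. We then put $\DD_n=\colim_w\cA^w$.

\emph{The inductive step.} Given $\cA^{w-1}$, let $Z$ be its part of weight $w$. By Lemma \ref{lem:first-weight} there are cofiber sequences
\begin{equation}\label{eq:latching}
\gr_\ell Z\longrightarrow(P_n)_{w,\ell}\longrightarrow Q(P_n)_{w,\ell}.
\end{equation}
The middle term is a finite sum of copies of $\hS$. By \eqref{eq:QP} and Lemma \ref{lem:segal}, the spectrum $\map(\Sigma^{-1}Q(P_n)_{w,\ell},\hS)$ is connective. So Lemma \ref{lem:extend} applies to $Z$.

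Put
$$Y=(\DD_{n-1})_w\oplus\bigoplus_\mu\hS\langle\ell(\mu)\rangle,$$
where $\mu$ runs through the monomials of weight $w$ divisible by $u_n$, and $\ell(\mu)$ is the length of $\mu$. Then $\gr Y=(P_n)_w$. We define a filtered map $f\colon Z\to Y$ that induces the given map $\gr Z\to(P_n)_w$. Its first component is the structure map to $\DD_{n-1}$, and the other components are supplied by Lemma \ref{lem:extend}. With $Z$ and $Y$ placed in weight $w$, set
$$\cA^w=\cA^{w-1}\otimes_{\Sym(Z)}\Sym(Y).$$
The universal property of this pushout provides the maps $\cA^w\to\DD_{n-1}$ and $\gr\cA^w\to P_n$, compatibly over $P_{n-1}$. The weights below $w$ are unchanged, and the part of weight $w$ becomes $Y$. The indecomposables change only in weight $w$, where they become the cofiber of $f$. This completes the step.

\emph{The choice in weight $w=p^n$.} Here the only monomial $\mu$ is $u_n$, and we choose the corresponding component $g\colon|Z|\to\hS$ of $f$ with more care. The only monomials of weight $p^n$ and length at most $p$ are $u_n$ and $u_{n-1}^p$. For $\ell=1$ the second map of \eqref{eq:latching} is an equivalence, and for $1<\ell<p$ its source and target vanish. Hence $F_{p-1}Z=0$, and there is a cofiber sequence
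$$\Sigma^{-1}\oSP^p\longrightarrow F_pZ\longrightarrow\hS\cdot u_{n-1}^p.$$
Since $\gr_1Z=0$, any choice of $g$ induces the required map on associated graded objects. On $\Sigma^{-1}\oSP^p$ we take $g$ to be the map $\partial$ of \eqref{eq:boundary}. It extends over $F_pZ$ because $\pi_{-1}\hS=0$, and then over $|Z|$ by Lemma \ref{lem:extend}.

With this choice, $F_pQ(\DD_n)_{p^n}$ is the cofiber of
$$F_pZ\longrightarrow\hS\cdot u_{n-1}^p\oplus\hS\cdot u_n.$$
This is the cofiber of $\partial$, namely $\SP^p$, and its projection to $\gr_p$ is the collapse map.
\end{proof}

\subsection{The underlying algebras}

\begin{proof}[Proof of Theorem \ref{thm:tower}]
Put $\widehat D_n=|\DD_n|$. In each weight it has a finite filtration whose layers are finite sums of copies of $\hS$. This filtration splits, because $\pi_{-1}\hS=0$. Let $u_i\in\pi_0F_1(\DD_n)_{p^i}$ be the class corresponding to $u_i$ under $F_1=\gr_1$. The monomials in these classes form a basis on associated graded objects. Hence $\pi_0\widehat D_n=\mathbb Z_p[u_0,\dots,u_n]$, and the maps in the tower act on the generators as stated.

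We next prove (2) for $\widehat D_n$. By Example \ref{ex:sp}, the filtered spectrum $(S^2\odot\DD_n)_{p^n}$ has one cell of dimension $2\ell$, in filtration $\ell$, for each monomial of weight $p^n$ and length $\ell$. Its $p$th filtration stage $X$ therefore has just two cells, of dimensions $2$ and $2p$. The natural map in \eqref{eq:Q} gives
$$\Sigma^{-2}X\longrightarrow F_pQ(\DD_n)_{p^n}\simeq\SP^p.$$
This is an equivalence on bottom cells, and on $\gr_p$ it is the standard map $\Sigma^{-2}S^{2p}\to\oSP^p$.

Let $\iota$ generate $H^0(\SP^p)$. Then $P^1\iota$ is the image of a class $q\in H^{2p-2}(\oSP^p)$. Under $\Sigma^{-2}\CP^p\to\SP^p$, the class $\iota$ pulls back to a generator $x\in H^2(\CP^p)$, and $P^1\iota$ pulls back to $x^p\ne0$. So $q$ restricts nontrivially to $\Sigma^{-2}S^{2p}$. It follows that $P^1$ is nonzero on $H^2(X)$. Since $H^2(X)$ is the restriction of $H^2\big((S^2\odot\widehat D_n)_{p^n}\big)$, this proves (2).

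Finally we return to $p$-local spectra. The algebra $\widehat D_n[1/p]$ is the discrete ring $\mathbb Q_p[u_0,\dots,u_n]$. Define
$$D_n=\widehat D_n\times_{\widehat D_n[1/p]}\mathbb Q[u_0,\dots,u_n].$$
In the monomial basis, each weight of this pullback is a finite sum of copies of the arithmetic square for $\bS$. So the $D_n$ form a tower satisfying (1), with $D_0=\bS[u_0]$. They satisfy (2) because $\widehat D_n$ is the weightwise $p$-completion of $D_n$. The map $D_n\to D_{n-1}$ is an equivalence in weights less than $p^n$, and we put $D_\infty=\lim_nD_n$.
\end{proof}

\section{Homotopic Hopf-Galois extensions of Ravenel spectra}\label{sec:main}

\subsection{The extensions}

\begin{notation}
Let $U_n=D_n^!$. These graded $\E_2$-algebras form a tower $U_0\to U_1\to\cdots\to U_\infty$, with $U_0=\bS[u_0]^!$. Using the map $e$ of Lemma \ref{lem:shear}, we define algebras
$$B_n=\bS\otimes_{\Phi U_0}\Phi U_n.$$
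For $0\le m<n\le\infty$ we put
$$C_{m,n}=D_m\otimes_{D_n}\bS,\qquad\Lambda_{m,n}=\Phi(C_{m,n}^!),\qquad K_{m,n}=\bS\otimes_{\Lambda_{m,n}}\bS.$$
Thus $\Lambda_{m,n}$ is an augmented $\E_2$-algebra with an $\E_2$-map to $\Phi U_m$.
\end{notation}

By Lemma \ref{lem:polynomial} and Theorem \ref{thm:tower}(1),
$$H_*(\Phi U_n;\Zp)=\Zp[y_0,\dots,y_n],\qquad |y_i|=2p^i-2.$$
Each $(U_n)_w$ is a finite spectrum, so $\Phi U_n$ is connective. We normalize $y_0$ so that $e(y_0)=1$. The homology of $\Phi U_n$ is free over that of $\Phi U_0$. Hence $B_n$ is connective, and the map $\Phi U_n\to B_n$ induces an isomorphism
\begin{equation}\label{eq:HB}
H_*(B_n;\Zp)\cong\Zp[y_0,\dots,y_n]/(y_0-1).
\end{equation}

\begin{proposition}\label{prop:extensions}
The map $B_m\to B_n$ is a homotopic Hopf-Galois extension with respect to the connective Hopf algebra $K_{m,n}$, and $H_*(K_{m,n};\Zp)\cong\Zp[y_{m+1},\dots,y_n]$.
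\end{proposition}

\begin{proof}
We first show that $\Lambda_{m,n}$ is connected. By Theorem \ref{thm:tower}(1),
$$(S^2\odot C_{m,n})\otimes\Zp\simeq\bigotimes_{i>m}\big(S^3\odot\bS[u_i]\big)\otimes\Zp,$$
where $i$ runs through the indices of the generators killed by $D_n\to D_m$. The part of $S^3\odot\bS[u_i]$ of weight $\ell p^i$ is a finite complex of dimension $3\ell$, by Example \ref{ex:sp}. After dualizing and applying $\Phi$ it becomes $(2p^i-3)\ell$-connective, and $2p^i-3\ge1$ since $i\ge1$. As $C_{m,n}^!$ is finite in each weight, its connectivity is detected by homology. So $\Lambda_{m,n}$ is connected.

The algebra $B_m$ is a right $\Phi U_m$-module in $\Alg$, hence a $\Lambda_{m,n}$-algebra. Because $\Phi$ is $\E_2$-monoidal and preserves colimits, it preserves relative tensor products of algebras. Lemma \ref{lem:em} therefore gives an equivalence
$$\Phi U_m\otimes_{\Lambda_{m,n}}\bS\simeq\Phi U_n$$
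of left $\Phi U_m$-modules in $\Alg$. Applying $\bS\otimes_{\Phi U_0}-$, we obtain
$$B_m\otimes_{\Lambda_{m,n}}\bS\simeq B_n$$
as algebras under $B_m$, and Proposition \ref{prop:galois} applies.

If we instead tensor over $\Phi U_m$ with $\bS$, along the augmentation, we obtain $K_{m,n}\simeq\bS\otimes_{\Phi U_m}\Phi U_n$. This gives the stated homology.
\end{proof}

\begin{proposition}\label{prop:e2}
The tower of algebras $B_n$ underlies a tower of $\E_2$-algebras.
\end{proposition}

\begin{proof}
The class $y_0$ lies in $\pi_{-2}(U_n)_1$. Inverting it gives a tower of graded $\E_2$-algebras $U_n[y_0^{-1}]$. Indeed, graded left $U_n$-modules form a monoidal $\infty$-category generated under colimits by shifts of the unit. The modules on which $y_0$ is locally nilpotent thus form a two-sided ideal, and $U_n[y_0^{-1}]$ is the graded endomorphism algebra of the unit in the quotient.

Let $B_n'$ be the weight zero part of $U_n[y_0^{-1}]$. It is an $\E_2$-algebra, and it is connective because it is the colimit of the connective spectra $\Sigma^{2w}(U_n)_w$. There are maps of algebras, natural in $n$,
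$$B_n'\longrightarrow\Phi\big(U_n[y_0^{-1}]\big)\longrightarrow\bS\otimes_{\Phi U_0}\Phi\big(U_n[y_0^{-1}]\big)\longleftarrow B_n.$$
The last map is an equivalence, since $e(y_0)=1$ is already invertible. The ring $H_*(B_n';\Zp)$ is polynomial on the classes $y_i/y_0^{p^i}$ with $i\ge1$. By \eqref{eq:HB}, the resulting map $B_n'\to B_n$ is an isomorphism on $\Zp$-homology, hence an equivalence.
\end{proof}

\subsection{The Steenrod coaction}

\begin{proposition}\label{prop:coaction}
After rescaling the $y_j$ with $j\geq1$ by units, the coaction of $\mathcal A_*$ on $H_*(\Phi U_n)$ is given by
$$\psi(y_j)=\sum_{i=0}^j\zeta_i\otimes y_{j-i}^{p^i}.$$
Consequently $H_*(B_n)$ is isomorphic, as a comodule algebra, to $\Fp[\zeta_1,\dots,\zeta_n]\subset\mathcal A_*$.
\end{proposition}

\begin{proof}
The functor $\Phi$ is monoidal and acts on each weight by an even suspension, so we may compute in $H_*(U_n)$. The comultiplication of $U_n$ is a map of graded spectra. The elements of $H_*(U_n)$ that are primitive for it therefore form an $\mathcal A_*$-subcomodule in each weight. Since $H_*(U_n)$ is polynomial on the primitive classes $y_i$, the primitives of weight $p^j$ have basis $y_{j-i}^{p^i}$ for $0\le i\le j$. Hence
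$$\psi(y_j)=\sum_{i=0}^ja_{j,i}\otimes y_{j-i}^{p^i},\qquad a_{j,0}=1,\quad |a_{j,i}|=2p^i-2.$$

The class $y_j$ comes from $U_j$, where it generates $H_{-2}((U_j)_{p^j})=H^2((S^2\odot D_j)_{p^j})$. By Theorem \ref{thm:tower}(2), $a_{j,1}$ is a nonzero multiple of $\zeta_1$. Rescaling $y_1,y_2,\dots$ in turn, we arrange that $a_{j,1}=\zeta_1$ for all $j\geq 1$.

Coassociativity of $\psi$ gives
$$\Delta a_{j,i}=\sum_{k=0}^ia_{j,k}\otimes a_{j-k,\,i-k}^{p^k}.$$
Let $i\ge2$, and suppose that $a_{j,k}=\zeta_k$ for all $k<i$ and all $j\geq k$. Then $a_{j,i}-\zeta_i$ is primitive in $\mathcal A_*$. The nonzero primitives of even degree in $\mathcal A_*$ lie in the degrees $2(p-1)p^r$. The degree $2p^i-2=2(p-1)(1+p+\cdots+p^{i-1})$ is not of this form. So $a_{j,i}=\zeta_i$, and the formula follows by induction on $i$.

Setting $y_0=1$ as in \eqref{eq:HB}, we see that $y_j\mapsto\zeta_j$ is an isomorphism of comodule algebras.
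\end{proof}

\subsection{Identification of the tower}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Propositions \ref{prop:extensions} and \ref{prop:e2} give the tower and prove (2). It remains to prove (1).

Each of $B_n$, $T(n)$ and $BP$ is connective of finite type and has one-dimensional $H^0$. A generator of $H^0$ induces a map from its homology to $\mathcal A_*$. For $B_n$, Proposition \ref{prop:coaction} shows that this map is injective with image $\Fp[\zeta_1,\dots,\zeta_n]$. The same holds for $T(n)$, and for $BP$ with $n=\infty$ \cite[\S\S 4.1, 6.5]{ravenel}. It follows that any map between $B_n$ and $T(n)$, or between $B_\infty$ and $BP$, that is nonzero on $H_0$ is an equivalence.

By \eqref{eq:HB}, $B_n$ has only even-dimensional cells. Since $\pi_*BP$ is even, the unit of $BP$ extends to a map of spectra $B_n\to BP$. For $n=\infty$ this map is an equivalence. For $n<\infty$ it is an isomorphism on homology in degrees less than $2p^{n+1}-2$, so $\pi_iB_n=0$ for all odd $i\le2p^{n+1}-4$.

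Let $1\le n<\infty$. The obstructions to extending the canonical class in $\widetilde B_n^2(\CP^1)$ over $\CP^{p^n}$ lie in the groups $\pi_{2j-3}B_n$ with $2\le j\le p^n$, which vanish. By Proposition \ref{prop:e2}, $B_n$ is homotopy commutative. Such a partial orientation therefore determines a map of homotopy ring spectra $X(p^n)\to B_n$ \cite[Proposition 6.5.4]{ravenel}. Its restriction to the multiplicative summand $T(n)$ is unital, hence an equivalence. The case $n=0$ is trivial.

For $n=\infty$ we use the theorem of Chadwick and Mandell that every map of homotopy ring spectra from $MU$ to an $\E_2$-algebra with even homotopy is represented by an $\E_2$-map \cite{chadwick-mandell}. Applied to Quillen's idempotent, it gives $BP$ its $\E_2$-structure, together with an $\E_2$-map $BP\to MU_{(p)}$. Applied to a complex orientation of $B_\infty$, it gives an $\E_2$-map $MU_{(p)}\to B_\infty$. The composite $BP\to B_\infty$ is unital, hence an equivalence of $\E_2$-algebras.
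\end{proof}

\begin{remark}
The proof yields an $\E_2$-algebra $\Lambda=\Lambda_{0,\infty}$ with two $\E_2$-maps to $\bS$. One is the augmentation, and the other is the composite $\Lambda\to\Phi U_0\xrightarrow{e}\bS$. Using one map on each side, we have
$$BP\simeq\bS\otimes_\Lambda\bS.$$
The Thom spectrum of a loop map defined on a connected group $G$ has a presentation of the same shape, with $\Lambda=\Sigma^\infty_+\Omega G$. For $BP$, the Koszul dual of $C_{0,\infty}$ replaces this group ring.
\end{remark}

\appendix

\section{A technical lemma}\label{app}

Here we prove the connectivity estimate used in Proposition \ref{prop:filtered}. All spectra are $p$-complete, and we write $X^\vee=\map(X,\hS)$.

\begin{lemma}\label{lem:segal}
For every $\ell\ge1$, the spectrum $(\Sigma^{-1}\oSP^\ell)^\vee$ is connective.
\end{lemma}

\begin{proof}
Only the case $\ell=p^k$ needs attention. Put $L(k)=\Sigma^{-k}\oSP^{p^k}$, so that $L(0)=\hS$, and put $L(-1)=0$. We must show that $L(k)^\vee$ is $(k-1)$-connective. This is clear for $k=0$. Let $V=\Fp^k$ and $G=GL(V)$. We use four known facts.
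\begin{enumerate}
\item The homology of $L(k)$ has finite type and begins in degree $2(p^k-1)-k$ \cite{nakaoka,mitchell-priddy}.
\item The Steinberg idempotent of $G$ splits off from $\Sigma^\infty_+BV$ a summand $M(k)\simeq L(k)\oplus L(k-1)$ \cite{mitchell-priddy}.
\item By the Segal conjecture \cite{agm,carlsson} and the tom Dieck splitting,
$$(\Sigma^\infty_+BV)^\vee\simeq\bigoplus_{W\le V}\Sigma^\infty_+B(V/W).$$
This equivalence is compatible up to homotopy with automorphisms of $V$, which permute the summands in the evident way.
\item The Steinberg module $\St_k$ of $G$ over $\Fp$ is projective, absolutely simple and self-dual, of dimension $p^{k(k-1)/2}$. It is trivial for $k\le1$. Its restriction to the stabilizer $G_d$ of a $d$-dimensional subspace is induced from the module $\St_d\boxtimes\St_{k-d}$ of the Levi subgroup \cite{reeder}.
\end{enumerate}

Write $\chi(X)$ for the Poincar\'e series of $H_*(X)$. By (2) and (4), $\chi(M(k))$ records the multiplicities of $\St_k$ in $H_*(BV)$, and $\chi(M(k)^\vee)$ records its multiplicities in $H_*((\Sigma^\infty_+BV)^\vee)$. By (3), the latter $G$-module is
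$$\bigoplus_{d=0}^k\operatorname{Ind}_{G_d}^GH_*(B\Fp^{k-d}),$$
where $G_d$ acts through its quotient $GL_{k-d}(\Fp)$. Frobenius reciprocity and (4) identify $\Hom_G(\St_k,-)$ of the $d$th summand with
$$\Hom_{GL_d(\Fp)}(\St_d,\Fp)\otimes\Hom_{GL_{k-d}(\Fp)}\big(\St_{k-d},H_*(B\Fp^{k-d})\big).$$
The first factor is $\Fp$ for $d\le1$. It vanishes for $d\ge2$, since $\St_d$ is then simple and nontrivial. Hence, for $k\ge1$,
$$\chi(M(k)^\vee)=\chi(M(k))+\chi(M(k-1)).$$
Substituting (2) and using induction on $k$, we obtain
$$\chi(L(k)^\vee)=\chi(L(k))+\chi(L(k-1)).$$

By (2) and (3), $L(k)^\vee$ is a summand of a connective $p$-complete spectrum, so its connectivity is detected by mod $p$ homology. By (1), this homology begins in degree $2(p^{k-1}-1)-(k-1)$. That number is at least $k-1$, because $p^{k-1}\ge k$.
\end{proof}

\end{document}
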